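\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\newcommand{\E}{\mathbf{E}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ip}[2]{\langle #1,\, #2\rangle}

\title{Approximating the Permanent with\\ Annealing and Learned Scalings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the permanent of a random $n\times n$ $(0,1)$-matrix can be approximated within a factor of $1+\epsilon$ in time $\tO(n^2\epsilon^{-2})$, for every density $p=p(n)$, by an algorithm whose accuracy guarantee holds on all inputs. Harviainen, R\"oysk\"o, and Koivisto (2021) obtained the bound $O(n^{1.5+\alpha/p})$ for fixed $p$ and $\alpha>1/2$. For fixed $0<p<1$, our exponent $2$ is optimal. We then drop the assumption of randomness and approximate the permanent of any nonnegative matrix in time $\tO(n^{5/2}+n^2\epsilon^{-2})$. This improves on the $\tO(n^3\epsilon^{-2})$ bound of Chen, Guo, Vigoda, and Yang (2026).
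\end{abstract}

\section{Introduction}

For an $n\times n$ matrix $A=(a_{uv})$, the permanent
\[
 \per A:=\sum_{\pi}\prod_{u} a_{u\pi(u)}
\]
is the total weight of the bijections $\pi$ from the rows to the columns. Exact evaluation is \#P-hard \cite{Valiant}. For nonnegative $A$ one therefore asks for an \emph{$(\epsilon,\delta)$-approximation}, an estimate that misses $\per A$ by more than a factor of $1+\epsilon$ with probability at most $\delta$. Jerrum, Sinclair, and Vigoda \cite{JSV} showed that polynomial time suffices. The bound has since dropped to $\tO(n^7)$ \cite{BSVV}, to $\tO(n^6)$ \cite{CVY}, and most recently to $\tO(n^3\epsilon^{-2})$ \cite{CGVY}.

One hopes for more on typical inputs. Write $A\in\cB(n,p)$ if the entries are independently $1$ with probability $p$ and $0$ otherwise. Simple unbiased estimators are fast on most dense matrices of this kind \cite{FJ,FK}, but they do not tell the user whether the matrix at hand is among them. A \emph{trustworthy} scheme, in the terminology of Frieze and Jerrum \cite{FJ}, is accurate on every input, and only its running time relies on the random model. Building on the rejection samplers of Huber and Law \cite{Huber,HuberLaw}, Harviainen, R\"oysk\"o, and Koivisto \cite{HRK} gave such a scheme with expected time $O(n^{1.5+\alpha/p})$, for any fixed $p$ and $\alpha>1/2$. This exponent always exceeds $2$, and it exceeds $3$ when $p\le 1/3$. Yi's deterministic scheme for dense matrices with a spectral gap \cite{Yi} also has an exponent that depends on the density.

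In this paper, we remove the dependence on $p$. Our scheme runs in time $\tO(n^2\epsilon^{-2})$ on almost all $A\in\cB(n,p)$, for every function $p=p(n)$ (Theorem~\ref{thm:random}). The same bound holds whenever the ratio of near-perfect to perfect matchings is at most quasipolynomial (Theorem~\ref{thm:ratio}). Both results come from an algorithm that sums over \emph{all} matchings of a bipartite graph in time quadratic in $n$ and polylogarithmic in the largest edge weight.

We also improve the worst case, to $\tO(n^{5/2}+n^2\epsilon^{-2})$ (Theorem~\ref{thm:worst}). The task there is to scale the rows and columns so that perfect matchings dominate the sum while the entries stay polynomially bounded. We find such a scaling in $\tO(\sqrt n)$ rounds of near-quadratic cost, whereas the cooling schedule of \cite{CGVY} has $\tO(n)$ rounds.

Several ingredients have precedents. The moves of our chain and the encoding of paths are those of Jerrum and Sinclair \cite{JS}. Switching a single path to couple two distributions is central in \cite{CVY,CGVY}, and \cite{CGVY} already draws a perfect matching in time $\tO(n^2)$ once a suitable scaling is known. Miao and Yin \cite{MY} learn transition rates from hole probabilities and count all matchings along one annealing trajectory, in time $\tO(n^2\epsilon^{-2})$ for any \emph{fixed} edge weight; we need unbounded weights. Our estimator is that of Jarzynski \cite{Jarzynski} and Neal \cite{Neal}. Guo, Tao, and Chen \cite{GTC} analyzed it in continuous spaces by a transport cost instead of a mixing time, as we do for matchings. Kudria, Luo, and Majid \cite{KLM} and Dong and Jain \cite{DJ} approximate the permanent coarsely by convex minimization of a sum over all matchings. Our accelerated minimization adapts Sherman's area convexity \cite{Sherman,JT}.

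We count real arithmetic operations, exponentials, logarithms, and uniform random numbers at unit cost. We assume that $n$ is large, that the largest entry of $A$ is $1$, and that its positive entries are at least $\exp(-n^{O(1)})$. After normalization this covers all entries with polynomially many bits. The notation $\tO$ hides powers of $\log(n/\epsilon)$, and $C$ denotes a large absolute constant. Lemmas marked with $\star$ are proved in the appendix.

\section{Matchings with holes}

We first collect properties of random matchings and then introduce a Markov chain for them.

\subsection{The monomer--dimer distribution}

View the rows and columns as the two sides of a bipartite graph with edge weights $\lambda_{uv}\ge0$. A matching $M$ has weight $\lambda(M):=\prod_{e\in M}\lambda_e$ and probability $\mu(M):=\lambda(M)/Z(\lambda)$, where $Z(\lambda)$ sums the weights of the matchings of all sizes. An unmatched vertex is a \emph{hole}. Let $1_v$ indicate that $v$ is a hole, let $\mu_v$ be $\mu$ conditioned on this event, and put
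\[
 q_v:=\E[1_v]\,,\qquad q_{vw}:=\E[1_v1_w]\,,\qquad \kappa_w:=1+\sum_y\lambda_{wy}q_y\,.
\]
\emph{Scaling} by a vector $\varphi$, indexed by the $2n$ vertices, replaces $\lambda_{uv}$ by $\lambda_{uv}\e^{\varphi_u+\varphi_v}$. It multiplies the permanent by $\e^{S(\varphi)}$, where $S(\varphi):=\sum_v\varphi_v$.

The symmetric difference $M\oplus N$ of two matchings consists of paths and cycles. \emph{Switching} a component, that is, exchanging its edges between $M$ and $N$, preserves $\lambda(M)\lambda(N)$. So if $M,N\sim\mu$ are independent and we condition on their union as a multiset, then each component takes its two states with equal probability, independently of the others.

For a hole $v$ of $M$, let $P_v$ be the possibly empty path of $M\oplus N$ that starts at $v$. If $M\sim\mu_v$ and $N\sim\mu$ are independent, then switching shows that $M\oplus P_v\sim\mu$. Moreover, $v$ has the same partner in $M\oplus P_v$ as in $N$.

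Parts (a) and (d) of the next lemma are forms of known facts \cite{HL,BGKNT}.

\begin{lemma}\label{lem:basic}
\begin{itemize}
\item[(a)] We have $\sum_{u\ne v}|\Cov(1_u,1_v)|=\Var(1_v)$, and $\Cov(1_u,1_v)\ge0$ when $u$ and $v$ are on opposite sides.
\item[(b)] Scaling by $\varphi$ changes $\ln q_v$ by at most $2\|\varphi\|_\infty$. It does not increase $q_v$ if $\varphi_v=\|\varphi\|_\infty$, and it does not decrease $q_v$ if $\varphi_v=-\|\varphi\|_\infty$.
\item[(c)] For $v$ and $w$ on opposite sides, $q_w\kappa_w\le1$ and $q_{vw}\kappa_w\le3q_v$. In particular, $\lambda_{vw}q_vq_w\le1$.
\item[(d)] If the row sums of $\lambda$ are at most $n$, then $\E|P_v|=O(\sqrt n)$ for independent $M\sim\mu_v$ and $N\sim\mu$. The same holds in every induced subgraph.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We have $2\Cov(1_u,1_v)=\E[(1_u(M)-1_u(N))(1_v(M)-1_v(N))]$. Condition on the union. For $u\neq v$, the expectation is plus or minus the probability that $u$ and $v$ are the two ends of a path, with the plus sign for opposite sides. For $u=v$, it is the probability that $v$ is an end of a nonempty path.

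(b) Apply (a) to $d\ln q_v=-q_v^{-1}\sum_u\Cov(1_v,1_u)\,d\varphi_u$ along the segment from $0$ to $\varphi$.

(c) The first bound follows from $1=q_w+\sum_y\lambda_{wy}q_{wy}$ and (a). For the second, take $M$ with a hole $y$ opposite to $w$, and $N$ with holes $v$ and $w$. The path of $M\oplus N$ at $w$ enters the side of $y$ only by edges of $M$, so it avoids $y$. Switch this path and add $wy$ to the first matching. This map on triples $(y,M,N)$ is injective, multiplies the weight by $\lambda_{wy}$, and leaves $v$ a hole in at least one of the two matchings. Hence $\sum_y\lambda_{wy}q_yq_{vw}\le2q_v$. Now add $q_{vw}\le q_v$.

(d) Given that $vw\in N$, the pair $(N-vw,M)$ is an instance of the same experiment for $w$ in the graph without $v$. So the path is a walk that deletes the vertices it leaves, and stops at each vertex with its current hole probability. Suppose the walk is at a row $u$ with hole probability $q$, and let $q'_v$ be the hole probabilities after deleting $u$. It moves to $v$ with probability $q\lambda_{uv}q'_v$, and these probabilities sum to $1-q$. By Cauchy--Schwarz, it stops at $u$ or at the next vertex with probability
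\[
 q+q\sum_v\lambda_{uv}(q'_v)^2\ \ge\ q+\frac{(1-q)^2}{qn}\ \ge\ n^{-1/2}\,.\qedhere
\]
\end{proof}

\subsection{A chain with vertex rates}

Call numbers $r_w$ \emph{valid rates} if $1\le r_w\kappa_w\le100$ for all vertices $w$. Our chain runs in continuous time and has two kinds of events for each vertex $w$:
\begin{itemize}
\item[(i)] at rate $r_w$, the vertex $w$ drops its edge, if it has one;
\item[(ii)] for each hole $y$ opposite to $w$, at rate $r_w\lambda_{wy}$, it drops its edge, if any, and takes $wy$.
\end{itemize}
The chain is reversible with respect to $\mu$. Under $\mu$, the expected number of events per unit time is $\sum_wr_w\kappa_w=O(n)$, regardless of the weights.

The Dirichlet form $\cE(f)$ is half the sum, over matchings $M$ and events at $M$, of $\mu(M)$ times the rate times the squared increment of $f$. Put $\|g\|_*^2:=\sup_f\Cov(f,g)^2/\cE(f)$. Expanding in eigenfunctions gives the standard bound, for the stationary chain,
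\begin{equation}\label{eq:avg}
 \Var\Big(\frac1T\int_0^Tg(M_t)\,dt\Big)\le\frac{2\|g\|_*^2}{T}\,.
\end{equation}

\begin{lemma}\label{lem:chain}
Let the rates be valid.
\begin{itemize}
\item[(a)] We have $\|1_v\|_*^2=O(nq_v^2)$, and the function $g(M)=|M|$ has $\|g\|_*^2=O(n)$.
\end{itemize}
If the row sums of $\lambda$ are at most $n$, then also the following hold.
\begin{itemize}
\item[(b)] For sums over rows, $\|\sum_ub_u1_u\|_*^2=O(\sqrt n)\sum_ub_u^2q_u$. If $g$ depends only on the partner, if any, of one vertex, then $\|g\|_*^2=O(\sqrt n)\,\E[g^2]$.
\item[(c)] Every $f$ satisfies $\Var(f)=O(n)\,\cE(f)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $M,N\sim\mu$ be independent. If $v$ is a hole of $M$, we can go from $M$ to $M\oplus P_v$ by events of type (ii), inserting the $N$-edges of $P_v$ in order from $v$. Let $D_v$ be the sum of the squared increments of $f$ on the way, so that $(f(M)-f(M\oplus P_v))^2\le|P_v|D_v$.

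Suppose this route uses the event in which $w$ takes the hole $y$ in a matching $X$. Then the multiset $Y:=M+N-X-wy$ is a matching with holes $v$ and $w$, and $\lambda(M)\lambda(N)=\lambda(X)\lambda_{wy}\lambda(Y)$. The component of $X\oplus Y$ at $y$ is the part of $P_v$ that has already been switched. Hence the event and $Y$ determine $(v,M,N)$. The total probability of the triples that use the event is thus at most $\mu(X)\lambda_{wy}q_w$, and at most $\mu(X)\lambda_{wy}q_{vw}$ for fixed $v$. By Lemma~\ref{lem:basic}(c), $q_w\le r_w$ and $q_{vw}\le3q_vr_w$. Therefore
\begin{equation}\label{eq:flow}
 \E\sum_v1_v(M)D_v\le2\cE(f)\,,\qquad \E[D_v\mid 1_v(M)=1]\le6\cE(f)\,.
\end{equation}

We have $\Cov(f,1_v)=\E[1_v(M)(f(M)-f(M\oplus P_v))]$. Since $|P_v|\le2n$, the second bound in \eqref{eq:flow} gives the claim for $1_v$. The first bound and Cauchy--Schwarz give
\[
 \Big\|\sum_ub_u1_u\Big\|_*^2\le2\,\E\sum_ub_u^2\,1_u(M)\,|P_u|\,.
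\]
The paths from distinct row holes of $M$ are disjoint, and $|M|=n-\sum_u1_u$. This proves (a). With Lemma~\ref{lem:basic}(d), the same inequality proves the first claim of (b).

Next let $g$ depend only on the partner of $v$. We may assume $\E[g]=0$. For independent $M\sim\mu_v$ and $N\sim\mu$,
\[
 \Cov(f,g)=\E[g(N)f(M\oplus P_v)]=\E\big[g(N)\big(f(M\oplus P_v)-f(M)\big)\big]\,.
\]
The square of this is at most $\E[g(N)^2|P_v|]\cdot6\cE(f)$. Given the partner of $v$ in $N$, the mean of $|P_v|$ is $O(\sqrt n)$, by Lemma~\ref{lem:basic}(d) in the graph without $v$. This completes (b).

For (c), apply the Efron--Stein inequality conditionally on the union. As $f(M)$ and $f(N)$ have the same conditional law,
\[
 \Var(f)=\tfrac12\E\big(f(M)-f(N)\big)^2\le\tfrac12\E\sum_Q\big(f(M)-f(M\oplus Q)\big)^2\,,
\]
where $Q$ runs over the components of $M\oplus N$. By the switching symmetry, at the cost of a factor $2$ we need only count the paths that have an end at a hole of $M$. By \eqref{eq:flow} they contribute $O(n)\cE(f)$.

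A cycle with $k$ rows can be switched in $k+1$ events, starting from any of its rows $u$: first $u$ drops its edge $uv$, and then we follow the route of $(v,M-uv,N)$. Average over the $k$ choices of $u$. The term of the cycle is then at most twice the sum of the squared increments over all $k$ routes. The first events contribute $O(n)\cE(f)$ in total, because $r_u\ge1/(n+1)$. For the other events, note that $(v,M-uv,N)$ determines $u$ as the other end of its path, and that $\mu(M)\le n\,\mu(M-uv)$. So they too contribute $O(n)\cE(f)$, by \eqref{eq:flow}.
\end{proof}

\section{Annealing in quadratic time}

This section turns Lemma~\ref{lem:chain}(a) into an algorithm for $Z(\lambda)$, and then for the permanent. No bound on the mixing time is needed.

\subsection{A single trajectory}

Let $0<\epsilon\le1$, and let $R\ge1$ be an integer with $\e^{-R}\sum_e\lambda_e\le\epsilon/100$. Here $\tO$ also hides powers of $\log R$. Put $\lambda_t:=\e^{R(t/T-1)}\lambda$ for $0\le t\le T$, and divide $[0,T]$ into $R$ equal \emph{stages}. Suppose that for each stage we know rates that are valid throughout it.

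\begin{description}
\item[Function] \textsc{Anneal}$(\lambda,R,T)$
\item[~A1] Run the chain with weights $\lambda_t$ from $M_0=\emptyset$ until time $T$
\item[~A2] If the number of events exceeds $CnT$ then abort, return $W\gets0$
\item[~A3] Return $M_T$ and $W\gets\exp\big(\frac RT\int_0^T|M_t|\,dt\big)$
\end{description}

To simulate a stage, tabulate the event rates for its final weights in time $O(n^2)$, and keep the holes $y$ in a balanced tree with weights $\sum_wr_w\lambda_{wy}$. Propose events at the tabulated rates, and accept each with the ratio of its true rate to the tabulated one, which is at least $1/\e$. We count all proposals as events. Each takes time $O(\log n)$.

\begin{lemma}\label{lem:anneal}
For a suitable $T=\tO(nR^2\epsilon^{-2})$, the output $W$ is within a factor of $1+\epsilon$ of $Z(\lambda)$ with probability at least $0.9$. Moreover, $\E[W;\,M_T=M]\le\lambda(M)$ for every matching $M$.
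\end{lemma}

\begin{proof}
Let $\pi_t$, $\mathcal L_t$, and $\cE_t$ be the stationary law, generator, and Dirichlet form at time $t$. First consider the process started from $\pi_0$ and never aborted. Put
\[
 V_t:=\partial_t\ln\pi_t=\frac RT\big(|M|-\E_{\pi_t}|M|\big)\,,\qquad Y_t:=\exp\int_0^tV_s(M_s)\,ds\,.
\]
Then $Y_T=WZ(\lambda_0)/Z(\lambda)$. The forward equation gives Jarzynski's identity
\begin{equation}\label{eq:jar}
 \E[Y_t;\,M_t=M]=\pi_t(M)\,.
\end{equation}
Since $\pi_0(\emptyset)=1/Z(\lambda_0)$, restricting to $M_0=\emptyset$ proves the second claim.

Fix $s<s'$. For the process started from $\pi_s$ at time $s$, define $g_t$ by $g_t(M)\pi_t(M)=\E[\sqrt{Y_t/Y_s};\,M_t=M]$. Then $g_s=1$ and $\partial_tg_t=\mathcal L_tg_t-V_tg_t/2$, whence
\[
 \partial_t\E_{\pi_t}[g_t^2]=-2\cE_t(g_t)\,,\qquad \partial_t\E_{\pi_t}[g_t]=\tfrac12\Cov_{\pi_t}(V_t,g_t)\,.
\]
Let $a:=\E_{\pi_{s'}}[g_{s'}]$. The first identity gives $\int_s^{s'}\cE_t(g_t)\,dt\le(1-a^2)/2\le1-a$. The second then gives
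\[
 1-a\le\tfrac12\Big(\int_s^{s'}\|V_t\|_*^2\,dt\Big)^{1/2}(1-a)^{1/2}\,.
\]
By \eqref{eq:jar}, the Markov property, and Lemma~\ref{lem:chain}(a), the original process satisfies
\[
 \E\big(\sqrt{Y_{s'}}-\sqrt{Y_s}\big)^2=2-2a=O\big(nR^2(s'-s)/T^2\big)\,.
\]

Divide $[0,T]$ into $2^m$ equal intervals, where $m:=\lceil\log_2(10nR)\rceil$. At a grid point, $\sqrt{Y_t}-1$ is a sum of increments over dyadic intervals, at most one of each length. The squared increments of any one length have expected sum $O(nR^2/T)$. So for $T=Cm^2nR^2\epsilon^{-2}$, with probability at least $0.99$, we have $|\sqrt{Y_t}-1|\le\epsilon/10$ at all grid points. In that case $Y_t\ge1/2$ at all times, because $\ln Y_t$ changes by at most $1/10$ within an interval. Also, $W$ is then accurate, because $1\le Z(\lambda_0)\le\e^{\epsilon/100}$.

By \eqref{eq:jar}, the expected number of events at times when $Y_t\ge1/2$ is $O(nT)$. So step A2 adds at most $0.01$ to the failure probability. Starting from $\emptyset$ instead of $\pi_0$ adds at most another $0.01$.
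\end{proof}

\subsection{Learning the rates}

Call a random matching \emph{warm} if its law is at most $O(1)$ times $\mu$, pointwise.

\begin{theorem}\label{thm:oracle}
Let the entries of $\lambda$ be at most $\e^R$, with $R\ge1$. In time $\tO(n^2R^3\epsilon^{-2})$, and with failure probability at most $n^{-10}$, one can compute $Z(\lambda)$ within a factor of $1+\epsilon$, every $q_v$ within a factor of $2$, and valid rates. Independent warm matchings can then be drawn in expected time $\tO(n^2R^2)$ each.
\end{theorem}

\begin{proof}
Let $R':=\lceil R+\ln(100n^2/\epsilon)\rceil$. We treat the weights $\lambda^{(j)}:=\e^{j-R'}\lambda$ for $j=0,1,\dots,R'$ in turn. For $j=0$, all $q_v$ are at least $0.99$.

Suppose we know the hole probabilities within a factor of $2$ for $\lambda^{(0)},\dots,\lambda^{(j-1)}$. During a stage the weights change by a factor of at most $\e$, and by Lemma~\ref{lem:basic}(b) so do the hole probabilities. Hence $2\e$ divided by the estimate of $\kappa_w$ at the start of a stage is a valid rate throughout it. We can thus run \textsc{Anneal} up to $\lambda^{(j)}$ with constant accuracy. The median $\widehat Z$ of $\tO(1)$ runs is within a factor of $2$ of $Z(\lambda^{(j)})$, except with negligible probability.

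Now accept the final matching of a new run with probability $\min\{1,W/\widehat Z\}$. By Lemma~\ref{lem:anneal}, acceptance has probability $\Omega(1)$ and the accepted matching is warm. From it, run the chain for $\lambda^{(j)}$ for time $Cn$ and record the time average of each $1_v$. A warm start increases the probability of any event by only a constant factor. So by \eqref{eq:avg} and Lemma~\ref{lem:chain}(a), for each $v$, with probability at least $0.9$ the run has $O(n^2)$ events and estimates $q_v$ within a factor of $2$. Medians of $\tO(1)$ repetitions, each with a time limit, complete the induction step.

Finally, take the median of $O(\log n)$ runs of \textsc{Anneal} for $\lambda$ with accuracy $\epsilon$.
\end{proof}

\subsection{From all matchings to perfect matchings}\label{se:good}

Call a scaling $\lambda$ of $A$ by $\varphi$ \emph{good} if $\sum_vq_v\le1$. An imperfect matching has at least two holes, so the imperfect matchings then weigh at most $\per\lambda$ in total. Consequently
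\begin{equation}\label{eq:good}
 \per A\ \le\ \e^{-S(\varphi)}\epsilon^nZ(\lambda/\epsilon)\ \le\ (1+\epsilon)\per A\,.
\end{equation}
Goodness can be tested. If the estimates of the $q_v$ from Theorem~\ref{thm:oracle} sum to at most $1/2$, the scaling is good, and this test succeeds whenever $\sum_vq_v\le1/4$.

Let $Z_k$ be the total weight of the $k$-edge matchings of $A$. If $\per A>0$, put $\rho(A):=\max_kZ_{k-1}/Z_k$, and otherwise put $\rho(A):=0$. As the sequence $Z_k$ is log-concave \cite{HL}, the maximum is $Z_{n-1}/Z_n$.

\begin{theorem}\label{thm:ratio}
For any nonnegative $A$, an $(\epsilon,\delta)$-approximation of $\per A$ can be computed in expected time $\tO\big(n^2\epsilon^{-2}\log^3(2+\rho(A))\log\delta^{-1}\big)$, without knowing $\rho(A)$.
\end{theorem}

\begin{proof}
Test whether $\per A=0$ by a maximum flow computation, in time $\tO(n^2)$ \cite{Flow}. If not, test the scalings $\e^RA$ for $R=1,2,4,\dots$ until one passes, and apply Theorem~\ref{thm:oracle} to \eqref{eq:good}, with $\epsilon/3$ in place of $\epsilon$. Once $\e^R\ge20\rho(A)$, we have $\sum_vq_v\le2\sum_kk\,20^{-k}<1/4$. From then on each test fails with probability at most $n^{-10}$, which bounds the expected time. Return the median of $O(\log\delta^{-1})$ independent repetitions.
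\end{proof}

\section{Random matrices of any density}

We now apply Theorem~\ref{thm:ratio} to $\cB(n,p)$. Since that theorem guarantees accuracy on every input, the resulting scheme is trustworthy.

\subsection{Main result}

\begin{theorem}\label{thm:random}
Let $p=p(n)\in[0,1]$ be arbitrary. With probability $1-o(1)$ over $A\in\cB(n,p)$, the scheme of Theorem~\ref{thm:ratio} runs in expected time $\tO(n^2\epsilon^{-2}\log\delta^{-1})$.
\end{theorem}

\begin{remark}
For fixed $0<p<1$ the exponent cannot be improved. By the moment estimates of Frieze and Jerrum \cite[Eq.~(4) and Theorem~4]{FJ}, a random matrix with $m=\Theta(n^2)$ ones has $\ln\per A=\ln\big(n!\,(m/n^2)^n\big)+O(1)$ with probability $1-o(1)$. As $m$ has standard deviation $O(n)$, a $2$-approximation distinguishes $\cB(n,p)$ from $\cB(n,p+C/n)$ with constant advantage. Each entry contributes only $O(n^{-2})$ to the relative entropy between the two models. Hence any such algorithm must read $\Omega(n^2)$ entries.
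\end{remark}

\subsection{Proof of Theorem~\ref{thm:random}}

Let $d:=np$. If $d<\frac12\ln n$, then with probability $1-o(1)$ some row is zero and $\rho(A)=0$. For larger $d$ we use the fact that random graphs have short augmenting paths \cite{Motwani,BMST}. We include a proof of the version we need.

\begin{lemma}\label{lem:aug}
Let $d\ge\frac12\ln n$. With probability $1-o(1)$, either $\per A=0$ or every imperfect matching has an augmenting path of length $O(\log n)$.
\end{lemma}

\begin{proof}
Write $\Gamma(I)$ for the neighborhood of a set $I$ of vertices on one side. Let $20\le s\le n/3$ and $t\le2s$. Counting spanning trees, the expected number of sets $I$ with $|I|=s$, $|\Gamma(I)|=t$, and $I\cup\Gamma(I)$ connected is, for each side, at most
\[
 \binom{2n}{s+t}(s+t)^{s+t-2}p^{s+t-1}(1-p)^{s(n-t)}\le n(2\e d)^{3s}\e^{-ds/3}\le n\e^{-ds/4}\,.
\]
The sum over $s$ and $t$ is $o(1)$. Also, the probability that some $\lceil n/3\rceil$ rows and $\lceil n/3\rceil$ columns span no edge is at most $4^n\e^{-dn/9}=o(1)$. Assume that neither configuration occurs and that $\per A>0$.

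Fix an imperfect matching and a row hole. Let $I_i$ be the set of rows reachable from the hole by alternating paths with at most $2i$ edges. If $\Gamma(I_i)$ contains a hole, we have an augmenting path. Otherwise $|I_{i+1}|=|\Gamma(I_i)|+1$. This exceeds $|I_i|$ by Hall's condition, and it exceeds $2|I_i|$ while $20\le|I_i|\le n/3$. So more than $n/3$ rows are reached in $O(\log n)$ steps. Likewise, more than $n/3$ columns are reached from a column hole. An edge between the two sets completes an alternating walk between the holes, and this walk contains an augmenting path.
\end{proof}

A matching with $k-1$ edges is determined by a short augmenting path and the $k$-edge matching it produces. Thus $\rho(A)\le n^{O(\log n)}$, and Theorem~\ref{thm:random} follows.\qed

\section{Arbitrary matrices}

In general $\rho(A)$ can be exponentially large, and the vertices must be scaled individually. We state the result and then describe the two phases that find a good scaling.

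\subsection{Main result}

\begin{theorem}\label{thm:worst}
An $(\epsilon,\delta)$-approximation of the permanent of any nonnegative $n\times n$ matrix can be computed in time $\tO\big((n^{5/2}+n^2\epsilon^{-2})\log\delta^{-1}\big)$.
\end{theorem}

We may assume that $\per A>0$. We may also assume $\epsilon\ge2^{-n}$, for otherwise Ryser's exact algorithm \cite{Ryser} is fast enough. Replace each zero by $\epsilon a^n/n!$, where $a$ is the least positive entry. This multiplies the permanent by at most $1+\epsilon$. Now $-B\le\ln a_{uv}\le0$ for an integer $B=n^{O(1)}$.

We measure progress by the \emph{gap}
\[
 \Delta(\lambda):=\ln\big(Z(\lambda)/\per\lambda\big)\ge0\,.
\]
The first phase finds a scaling with gap $\tO(\sqrt n)$. The second turns it into a good scaling, in a number of rounds linear in the gap. We begin with the second phase, which resembles an auction algorithm \cite{Bertsekas}.

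\subsection{Closing a small gap}

\begin{description}
\item[Function] \textsc{Balance}$(\lambda,g)$
\item[~B1] Estimate every $q_v$ within a factor of $2$ by Theorem~\ref{thm:oracle}
\item[~B2] Scale each vertex by $+1$ if its estimate exceeds $\eta:=1/(500n)$, and by $-1$ otherwise
\item[~B3] If $\lceil8g\rceil$ rounds have been made then return $\lambda$; else go to B1
\end{description}

\begin{lemma}\label{lem:balance}
Let the row sums of $\lambda$ be at most $n$, and let $\Delta(\lambda)\le g$. If all estimates are correct, then the entries remain $n^{O(1)}$ throughout \textsc{Balance}, and the output is good.
\end{lemma}

\begin{proof}
Initially $q_v\ge1/(1+\sum_u\lambda_{uv})\ge1/(1+n^2)$. By Lemma~\ref{lem:basic}(b), $q_v$ can decrease only in a round in which $v$ is scaled up, and after such a round $q_v\ge\eta/(2\e^2)$. So all $q_v$ stay $\Omega(n^{-2})$, and Lemma~\ref{lem:basic}(c) bounds the entries.

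Similarly, $q_v$ can increase only in a round in which $v$ is scaled down, and after such a round $q_v\le2\e^2\eta$. Let $T$ be the number of rounds and $\varphi$ the total scaling. At the end, each $v$ therefore has $\varphi_v=T$ or $q_v\le2\e^2\eta$. The gap is a convex function of $\varphi$ with gradient $-q$. Its tangent at the final point gives
\[
 g\ \ge\ \sum_vq_v\varphi_v\ \ge\ T\Big(\sum_vq_v-8\e^2n\eta\Big)\,.
\]
Hence $\sum_vq_v\le1/4$.
\end{proof}

\subsection{A smooth objective}

For $c\in\mathbb R^{n\times n}$, let $\lambda[c]_{uv}:=n\e^{c_{uv}}/\sum_{y}\e^{c_{uy}}$, a matrix with row sums $n$. Consider configurations in which every row $u$ chooses a column $v$, either \emph{firmly}, with weight $\e^{c_{uv}}$, or \emph{loosely}, with weight $\e^{c_{uv}}/n$. The firm choices must form a matching, while the loose ones are unconstrained. The logarithm of the total weight is
\[
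 F(c)=\ln Z(\lambda[c])+\sum_u\ln\Big(\frac1n\sum_v\e^{c_{uv}}\Big)\,.
\]
Thus $F$ is convex and increasing. Its gradient $x(c)$ lists the probabilities that $u$ chooses $v$, so it has row sums $1$. In terms of $\lambda=\lambda[c]$,
\[
 x_{uv}=\Pr(uv\in M)+q_u\lambda_{uv}/n\,.
\]
Define the \emph{slacks} $s_{uv}(\varphi):=-\ln a_{uv}-\varphi_u-\varphi_v$. The matrix $\lambda[-s(\varphi)]$ is a scaling of $A$, and
\begin{equation}\label{eq:gap}
 \Delta\big(\lambda[-s(\varphi)]\big)=F(-s(\varphi))-S(\varphi)-\ln\per A\,.
\end{equation}
The first phase minimizes this function. For that purpose we round the numbers $\ln a_{uv}$ to multiples of $1/n$, which changes \eqref{eq:gap} by at most $2$. Below, squares of vectors and inequalities between vectors are entrywise.

\begin{lemma}\label{lem:smooth}
If $\|d\|_\infty\le1/(C\sqrt n)$, then $x(c+d)\le2x(c)$ and
\[
 F(c+d)\le F(c)+\ip{x(c)}{d}+C\sqrt n\,\ip{x(c)}{d^2}\,.
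\]
\end{lemma}

\begin{proof}
The Hessian of $F$ is the covariance matrix of the indicators $I_{uv}$ that $u$ chooses $v$. Given a loose choice $uv$, the matching has the monomer--dimer law on the graph without $u$. Given a firm choice $uv$, the rest of the matching has that law on the graph without $u$ and $v$. By Lemma~\ref{lem:basic}(d), used once or twice, either law can be coupled with $\mu$ so that $O(\sqrt n)$ edges differ in expectation. Let the other rows use the same loose choices in both copies. It follows that $\sum_{e'}|\Cov(I_e,I_{e'})|=O(\sqrt n)\,x_e$ for every $c$. Hence $\ln x_e$ is $O(\sqrt n)$-Lipschitz in the maximum norm, and $d^\top\nabla^2F\,d=O(\sqrt n)\ip{x}{d^2}$. Taylor's theorem completes the proof.
\end{proof}

Call a random matrix $X\ge0$ with row sums $1$ an \emph{estimator} of $x$ if $\E[X]=x$ and
\begin{equation}\label{eq:star}
 \Var\ip{X}{g}=O(n^{-1/2})\ip{x}{g^2}\quad\text{for every $g$ supported on one row or one column.}
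\end{equation}

\begin{lemma}\label{lem:est}
Given $c$, and unless a call to Theorem~\ref{thm:oracle} fails, an estimator of $x(c)$ can be sampled to total variation distance $n^{-10}$ in expected time $\tO(n^2)$.
\end{lemma}

\begin{proof}
Let $X_{uv}$ be the average of $1[uv\in M_t]+1_u(M_t)\lambda_{uv}/n$ over a stationary trajectory of duration $n$, for $\lambda=\lambda[c]$. In $\ip{X}{g}$, the first terms give a function of the partner of one vertex, with second moment at most $\ip{x}{g^2}$. The second terms give $\sum_ub_u1_u$ with $b_u=\sum_vg_{uv}\lambda_{uv}/n$, and $\sum_ub_u^2q_u\le\ip{x}{g^2}$ by Jensen's inequality. So \eqref{eq:star} follows from \eqref{eq:avg} and Lemma~\ref{lem:chain}(b). To approach stationarity, draw a warm matching and run the chain for time $O(n\log n)$. This suffices by Lemma~\ref{lem:chain}(c).
\end{proof}

The slacks can be polynomially large, so we compress them to a polylogarithmic range. Put $L:=\lceil2B+\ln(2n^2)\rceil+1$, $K:=10\ln n$, and $\cK:=\{\varphi:1\le s(\varphi)\le L\}$. For $\varphi\in\cK$ define
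\[
 z_e(\varphi):=\begin{cases}-s_e,&s_e\le K,\\-K-K\ln(s_e/K),&s_e>K,\end{cases}
 \qquad h_e(\varphi):=-\ln s_e\,.
\]
Both functions are convex and continuously differentiable, and have absolute value $\tO(1)$. Furthermore $z\ge-s$, $h\le0$, and $|z(\varphi)-z(\varphi')|\le K|h(\varphi)-h(\varphi')|$.

The next lemma provides a target. It is a variant of a bound of Kudria, Luo, and Majid \cite{KLM}.

\begin{lemma}[$\star$]\label{lem:target}
There is $\varphi^*\in\cK$ with $F(z(\varphi^*))-S(\varphi^*)\le\ln\per A+O(\sqrt n\log n)$.
\end{lemma}

\subsection{Accelerated descent}

The following method has a step size $\beta$ and polylogarithmic parameters $\gamma$ and $J$. We write $z_t$ and $h_t$ for $z(\varphi_t)$ and $h(\varphi_t)$.

\begin{description}
\item[Function] \textsc{Descend}$(A,T)$
\item[~D1] Choose any $\varphi_0\in\cK$; $\bar\varphi_0\gets\varphi_0$, $c_0\gets z_0$, $y_0\gets0$, $t\gets1$
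\item[~D2] $b_t\gets(1-\beta)c_{t-1}+\beta z_{t-1}-\beta\gamma h_{t-1}$
\item[~D3] $\hat x_t\gets$ the mean of $J$ independent estimators of $x(b_t)$; $y_t\gets(1-\beta)y_{t-1}+\beta\hat x_t$
\item[~D4] Find $\varphi_t\in\cK$ minimizing $\ip{y_t}{z(\varphi)}+\beta\gamma\ip{\hat x_t}{h(\varphi)}-S(\varphi)$ up to an additive $\beta$
\item[~D5] $c_t\gets(1-\beta)c_{t-1}+\beta z_t$, $\bar\varphi_t\gets(1-\beta)\bar\varphi_{t-1}+\beta\varphi_t$
\item[~D6] If $t=T$ then return $\bar\varphi_T$; else $t\gets t+1$, go to D2
\end{description}

The regularizer in D4 is weighted by the current gradient, as in area convexity \cite{Sherman,JT}. The last term of D2 compensates for the changes in these weights.

\begin{lemma}[$\star$]\label{lem:solve}
Step D4 can be carried out in time $\tO(n^2)$, with failure probability at most $n^{-10}$.
\end{lemma}

The main difficulty is noise. On a dense matrix, $\tO(n^2)$ events cannot determine the $n^2$ entries of the gradient accurately. However, D4 chooses only $2n$ variables. The next lemma shows that accuracy on single rows and columns, as in \eqref{eq:star}, is enough for this.

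\begin{lemma}[$\star$]\label{lem:noise}
There are $\gamma,J=\tO(1)$, with $\gamma\ge K$, such that the following holds. Let $\Psi$ be convex on $\cK$, and put $\Phi_w(\varphi):=\Psi(\varphi)+\ip{w}{z(\varphi)+\gamma h(\varphi)}$. Let $\hat x$ be the mean of $J$ independent copies of an estimator of $x$. Let $\varphi^\circ$ minimize $\Phi_x$ on $\cK$, and let $\hat\varphi$ minimize $\Phi_{\hat x}$ up to an additive $1$. Then there is a random variable $\zeta\ge0$ with $\E[\zeta]=\tO(\sqrt n)$ such that, simultaneously for all $\varphi\in\cK$,
\begin{align}
 \Phi_x(\varphi)&\ge\Phi_x(\hat\varphi)-\zeta\,,\label{eq:n1}\\
 \Phi_x(\varphi)+\ip{\hat x-x}{z(\varphi)-z(\varphi^\circ)}&\ge\Phi_x(\hat\varphi)+\ip{x}{(h(\varphi)-h(\hat\varphi))^2}-\zeta\,.\label{eq:n2}
\end{align}
\end{lemma}

We fix these $\gamma$ and $J$, and put $\beta:=1/(C'\gamma^2\sqrt n\ln L)$ for a sufficiently large constant $C'$.

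\begin{lemma}\label{lem:descend}
Suppose that D3 uses exact estimators and that D4 never fails. For a suitable $T=\tO(\sqrt n)$, the gap \eqref{eq:gap} at $\bar\varphi_T$ has expectation $\tO(\sqrt n)$.
\end{lemma}

\begin{proof}
For the analysis, continue the iteration past $T$. Put $x_t:=x(b_t)$ and $\xi_t:=\hat x_t-x_t$. Let
\[
 G_t(\varphi):=\ip{(1-\beta)y_{t-1}+\beta x_t}{z(\varphi)}+\beta\gamma\ip{x_t}{h(\varphi)}-S(\varphi)
\]
be the objective of D4 with $x_t$ in place of $\hat x_t$. Conditionally on the past, apply Lemma~\ref{lem:noise} with $\Phi_x=G_t/\beta$, and call its objects $\varphi_t^\circ$ and $\zeta_t$. As $\varphi_t^\circ$ is determined by the past, $\ip{\xi_t}{z(\varphi^\circ_t)}$ has mean zero. So $\nu_t:=\zeta_t-\ip{\xi_t}{z(\varphi_t^\circ)}$ has mean $\tO(\sqrt n)$. Define
\[
 d_t:=\ip{x_t}{(h_{t+1}-h_t)^2}\,,\qquad g_t:=z_t-\gamma(h_{t+1}-h_t)\,,\qquad m_t:=G_t(\varphi_t)-\beta\gamma\ip{x_t}{h_{t+1}}\,.
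\]
Inequality \eqref{eq:n2} at $\varphi_{t+1}$ reads $\ip{y_t}{z_{t+1}}-S(\varphi_{t+1})\ge m_t+\beta d_t-\beta\nu_t$. Substituting this into the definition of $m_{t+1}$ gives
\begin{equation}\label{eq:lower}
 m_{t+1}\ge(1-\beta)(m_t+\beta d_t-\beta\nu_t)+\beta\big(\ip{x_{t+1}}{g_{t+1}}-S(\varphi_{t+1})\big)\,.
\end{equation}

Next we bound $F$ at the points $c'_t:=c_t-\beta\gamma h_{t+1}$. They satisfy
\begin{align*}
 c'_{t+1}&=(1-\beta)c'_t+\beta g_{t+1}-\beta^2\gamma h_{t+1}\,,\\
 c'_{t+1}-b_{t+1}&=\beta(z_{t+1}-z_t)-\beta\gamma(h_{t+2}-h_t)\,.
\end{align*}
Both $c'_{t+1}-b_{t+1}$ and $b_{t+1}-b_t$ have maximum norm $O(\beta\gamma\ln L)$, so Lemma~\ref{lem:smooth} applies to them. It gives $x_{t+1}\le2x_t$. It also shows that, at $c'_{t+1}$, the function $F$ exceeds its tangent at $b_{t+1}$ by at most
\[
 O(\sqrt n\,\beta^2\gamma^2)(d_t+d_{t+1})\le\tfrac\beta4(d_t+d_{t+1})\,.
\]
Write the tangent at $b_t$ as $H_t+\ip{x_t}{\cdot}$. Since tangents lie below $F$,
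\begin{equation}\label{eq:upper}
 F(c'_{t+1})\le(1-\beta)F(c'_t)+\beta\big(H_{t+1}+\ip{x_{t+1}}{g_{t+1}}\big)+\tfrac\beta4(d_t+d_{t+1})+\beta^2\gamma n\ln L\,.
\end{equation}

Let $\bar H_0:=0$ and $\bar H_t:=(1-\beta)\bar H_{t-1}+\beta H_t$, and consider the potential
\[
 \Lambda_t:=F(c'_t)-S(\bar\varphi_t)-\bar H_t-m_t-\tfrac\beta4d_t\,.
\]
Subtract \eqref{eq:lower} from \eqref{eq:upper}. The terms with $g_{t+1}$ cancel, and the remaining coefficient of $\beta d_t$ is $\frac14-\frac34(1-\beta)<0$. Hence
\[
 \E[\Lambda_{t+1}]\le(1-\beta)\E[\Lambda_t]+\beta\cdot\tO(\sqrt n)\,.
\]
As $\Lambda_1\le n^{O(1)}$, we get $\E[\Lambda_T]\le\tO(\sqrt n)$ for some $T=O(\beta^{-1}\log n)$.

It remains to relate $\Lambda_T$ to the gap. Since $s$ is affine and $z\ge-s$, we have $-s(\bar\varphi_T)\le c_T\le c'_T$, so $F(-s(\bar\varphi_T))\le F(c'_T)$. Also $\beta d_T=\tO(\sqrt n)$. By \eqref{eq:n1} at $\varphi^*$,
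\[
 m_T\le\ip{y_T}{z(\varphi^*)}-S(\varphi^*)+\beta\zeta_T+\tO(\sqrt n)\,.
\]
Finally, $\E[\bar H_T+\ip{y_T}{z(\varphi^*)}]$ is the expectation of a combination of tangents of $F$, evaluated at $z(\varphi^*)$, with nonnegative coefficients that sum to $1-(1-\beta)^T$. It is therefore at most $F(z(\varphi^*))+1$. Altogether,
\[
 \E\big[F(-s(\bar\varphi_T))-S(\bar\varphi_T)\big]\le F(z(\varphi^*))-S(\varphi^*)+\tO(\sqrt n)\,,
\]
and Lemma~\ref{lem:target} completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:worst}}

Run \textsc{Descend}. By Lemmas~\ref{lem:est} and~\ref{lem:solve}, it can be coupled to agree with the exact iteration with probability $1-o(1)$. By Lemma~\ref{lem:descend} and Markov's inequality, with probability at least $0.98$ the scaling $\lambda[-s(\bar\varphi_T)]$ has gap at most a fixed $g=\tO(\sqrt n)$. By Lemma~\ref{lem:balance}, \textsc{Balance} turns it into a good scaling with entries $n^{O(1)}$.

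Unless a subroutine fails, the two phases make $\tO(\sqrt n)$ rounds of expected cost $\tO(n^2)$ each. Theorem~\ref{thm:oracle} and \eqref{eq:good} then give $\per A$ within a factor of $1+O(\epsilon)$ in time $\tO(n^2\epsilon^{-2})$. Abort any run that exceeds a large constant multiple of this time bound. A run still succeeds with probability at least $0.9$. Decrease $\epsilon$ by a constant factor and return the median of $O(\log\delta^{-1})$ runs.\qed

\section{Concluding remarks}

For random matrices of fixed density, trustworthy approximation of the permanent to constant accuracy costs no more than reading the matrix, up to logarithmic factors. The same upper bound holds at all densities. For arbitrary matrices we have not reached $\tO(n^2)$, and whether this is possible remains open. By Section~\ref{se:good}, it would suffice to find a good scaling with quasipolynomial entries in that time.

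Our scheme does not subsume the earlier ones in every respect. Unlike rejection sampling \cite{HRK}, it produces no exact samples. Unlike the algorithm of \cite{CGVY}, it is not strongly polynomial. We have not implemented it or optimized its logarithmic factors, and we make no claim about its speed in practice.

\appendix

\section{Proofs}

\subsection{Proof of Lemma~\ref{lem:target}}

Let $\eta_j:=2^{-j}n^{-1/2}$ for $j\ge0$. Among the scalings of $A$, minimize $\Delta+\eta_jS$. Up to a constant, this is
\[
 \ln\sum_Ma(M)\exp\Big(\sum_v\varphi_v\big(\eta_j-1_v(M)\big)\Big)\,.
\]
The minimum is attained, because $A$ is positive and the constant vector $\eta_j$ lies in the relative interior of the convex hull of the hole indicator vectors. At the minimum, $q_v=\eta_j$ for all $v$. Let $\Delta_j$ and $S_j$ be the values of $\Delta$ and $S$ there. Let $\alpha$ be the maximum of $\ln a(M)$ over perfect matchings $M$.

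By Lemma~\ref{lem:basic}(c), the scaled matrix $\lambda$ has row sums at most $\eta_j^{-2}$. Hence $\alpha+S_j\le2n\ln\eta_j^{-1}$. The edge probabilities divided by $1-\eta_j$ form a doubly stochastic matrix, so Birkhoff's theorem gives
\[
 (1-\eta_j)(\alpha+S_j)\ \ge\ \E\ln\lambda(M)\ =\ \ln Z(\lambda)+\E\ln\mu(M)\ \ge\ -n\ln(n+1)\,.
\]
By minimality, $\Delta_j-\Delta_{j+1}\le\eta_j(S_{j+1}-S_j)=O(n\eta_j\ln\eta_j^{-1})$. Also $\Delta_j\to0$, because the matching is perfect with probability at least $1-n\eta_j$. Summing over $j$ yields $\Delta_0=O(\sqrt n\log n)$.

Let $\varphi^*$ be the minimizer for $j=0$. Its matrix $\lambda=\e^{-s(\varphi^*)}$ has row sums at most $n$. The loose choices of each row thus have total weight at most $1$, and $F(-s(\varphi^*))\le\ln Z(\lambda)$. So \eqref{eq:gap} is at most $\Delta_0$ at $\varphi^*$.

All entries of $\lambda$ are at most $n$. Each column has an entry of size at least $1/(2n)$, since $\lambda_e\ge\Pr(e\in M)$. Hence any two column coordinates of $\varphi^*$ differ by at most $B+\ln(2n^2)$. Changing row coordinates does not affect \eqref{eq:gap}, so we can make the least slack in every row equal to $1$. Then $\varphi^*\in\cK$.

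Finally, $z(\varphi^*)$ and $-s(\varphi^*)$ differ only at edges with slack above $K$. In the model with $c=z(\varphi^*)$, each such edge is chosen with probability at most $2n\e^{1-K}$. So with probability at least $1/2$ none of them is chosen, and $F(z(\varphi^*))\le F(-s(\varphi^*))+\ln2$.\qed

\subsection{Proof of Lemma~\ref{lem:solve}}

We use two results on networks with $n'$ vertices, $m'$ arcs, and polynomially bounded integer data. With high probability, a minimum-cost flow can be found in time $\tO(m'+n'^{3/2})$ \cite{Flow}. If there is no negative cycle, single-source distances can be found in time $\tO(m')$, even with negative arc lengths \cite{BNW}.

Since $S(\varphi)=-\frac1n\sum_e(s_e+\ln a_e)$, the objective has the form $\sum_ef_e(s_e(\varphi))$, where each $f_e$ is convex and $n^{O(1)}$-Lipschitz on $[1,L]$. Keep $\varphi$ on a grid whose mesh $\omega$ is a sufficiently small negative integer power of $n$. Given the current slacks $s_e$, let $\tilde f_e\ge f_e$ be the piecewise linear interpolant of $f_e$ at $1$, $L$, $s_e$, and the points $s_e\pm2^j\omega$, $j\ge0$, that lie in $[1,L]$. Replace $\varphi$ by a minimizer of $\sum_e\tilde f_e$ on $\cK$.

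Let $s_e+d_e$ be the slacks at a true minimizer. If $|d_e|\ge\omega$, there is an interpolation point between $s_e+d_e/2$ and $s_e+d_e$. Convexity then gives
\[
 \tilde f_e(s_e+d_e/2)-f_e(s_e)\le\tfrac12\big(f_e(s_e+d_e)-f_e(s_e)\big)\,.
\]
If $|d_e|<\omega$, the same holds up to $\omega n^{O(1)}$. So each replacement halves the distance to the optimal value, up to $\omega n^{O(1)}$, and $O(\log n)$ replacements suffice.

To perform a replacement, round the slopes of the $\tilde f_e$ to multiples of $\omega$, which adds an error of the same order. After negating the column coordinates, each slack is a constant plus a difference of two coordinates. The problem is then the linear programming dual of a minimum-cost flow problem with $O(\log n)$ arcs per edge. The breakpoints give the costs, the slope increments give the capacities, and the linear terms give the demands. The bounds $1$ and $L$ give arcs of sufficiently large polynomial capacity. Parallel arcs can be avoided by using $O(\log n)$ copies of each vertex, joined by arcs of cost zero. Shortest distances in the residual network of an optimal flow give an optimal $\varphi$ on the grid. The total time is $\tO(n^2)$.\qed

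\subsection{Proof of Lemma~\ref{lem:noise}}

Write $\lesssim$ for an inequality up to a polylogarithmic factor that does not depend on $\gamma$. The idea is to split the graph weighted by $x$ into expanders. On an expander, the first-order effect of the noise is controlled by one statistic per vertex, and \eqref{eq:star} applies to these statistics.

\paragraph{Pieces.}
Let $s^\circ:=s(\varphi^\circ)$, and let $k_e$ be the power of two with $k_e\le s^\circ_e<2k_e$. Set aside the edges with $x_e<n^{-2}$, whose total weight is at most $1$. Group the other edges into $O(\log n)$ classes by $k_e$.

To each class, weighted by $x$, apply the usual expander decomposition \cite{KVV}: repeatedly remove a cut of conductance below $\chi:=1/(C\ln n)$ from a component. Charge the cut to its side of smaller volume. An edge is charged $O(\log n)$ times, so at most half of the weight is removed. Then repeat the procedure on the removed edges. After $O(\log n)$ repetitions the class is partitioned into \emph{pieces} of conductance at least $\chi$.

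A \emph{site} is a pair of a piece and one of its vertices. There are $\tO(n)$ sites. Let $d_i$ be the $x$-weighted degree of site $i$ in its piece. All these objects are independent of $\hat x$.

For $\varphi\in\cK$, put $\tau_e:=(s_e(\varphi)-s_e^\circ)/k_e$. On each piece, $\tau_e=\theta_i-\theta_j$ for the row site $i$ and the column site $j$ of $e$, with suitable numbers $\theta_i$. Shift these numbers to have $d$-weighted median zero on each piece. Let
\[
 \varrho(t):=\min\{t^2,|t|\}\,,\qquad Q(\varphi):=\sum_id_i\,\varrho(\theta_i)\,.
\]
For $\psi\in\{z,h\}$, expand around $\varphi^\circ$ to first order:
\[
 \psi_e(\varphi)-\psi_e(\varphi^\circ)=\ell^\psi_e\tau_e+D^\psi_e\,,\qquad|\ell_e^\psi|\le K\,.
\]
Then
\begin{equation}\label{eq:rem}
 0\le D_e^\psi\lesssim\varrho(\tau_e)\,,\qquad \varrho(\tau_e)+\big(h_e(\varphi)-h_e(\varphi^\circ)\big)^2\lesssim D^h_e\,.
\end{equation}
For $|\tau_e|\le1/2$ this is Taylor's theorem. For $|\tau_e|>1/2$, use $|\psi_e|\lesssim1$ and the identity $D_e^h=t-\ln(1+t)$, where $t=k_e\tau_e/s_e^\circ$.

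\paragraph{A Cheeger inequality.}
Let $w\ge0$ be edge weights with degree at most $3d_i$ at each site $i$. Suppose that in each piece, every set of at most half the $d$-volume has a cut of $w$-weight at least $\chi/2$ times its $d$-volume. We claim that, summing over the edges of the pieces,
\begin{equation}\label{eq:cheeger}
 Q(\varphi)\lesssim\sum_ew_e\,\varrho(\tau_e)\lesssim Q(\varphi)\,.
\end{equation}
The upper bound follows from $\varrho(a-b)\le4\varrho(a)+4\varrho(b)$. For the lower bound, let $\bar\varrho(t):=\operatorname{sgn}(t)\varrho(t)$. Integrating over level sets gives $\chi Q/2\le\sum_{e=ij}w_e|\bar\varrho(\theta_i)-\bar\varrho(\theta_j)|$. For $0<\upsilon\le1$,
\[
 |\bar\varrho(a)-\bar\varrho(b)|\le2|a-b|\min\{1,\max\{|a|,|b|\}\}\le\upsilon\big(\varrho(a)+\varrho(b)\big)+2\upsilon^{-1}\varrho(a-b)\,.
\]
Taking $\upsilon=\chi/12$ proves the claim. In particular, \eqref{eq:cheeger} holds for $w=x$.

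\paragraph{Cleaning the samples.}
Let $X$ be one of the $J$ estimators. Obtain $X'$ from $X$ by zeroing the edges set aside, and the edges at every site $i$ whose $X$-degree $\hat d_i$ exceeds $2d_i$. By \eqref{eq:star},
\[
 \E[\hat d_i;\,\hat d_i>2d_i]\le2\,\E(\hat d_i-d_i)^2/d_i=O(n^{-1/2})\,,
\]
so $\E\|X-X'\|_1\lesssim\sqrt n$. The vector $X'':=X'+x-\E[X']$ is nonnegative, has mean $x$, has degrees at most $3d_i$, and equals $x$ on the edges set aside. Let $\tilde x$ be the mean of the $J$ vectors $X''$. Then $\E\|\hat x-\tilde x\|_1\lesssim\sqrt n$.

For $\psi\in\{z,h\}$, write
\[
 \sum_e(\tilde x_e-x_e)\ell_e^\psi\tau_e=\sum_ig_i^\psi\theta_i\,,\qquad g_i^\psi:=\pm\sum_{e\ni i}(\tilde x_e-x_e)\ell_e^\psi\,,
\]
with the plus sign for row sites. Let $\sigma\le\chi/2$ be a small inverse polylogarithmic number, independent of $\gamma$, to be fixed below.

The Laplacian of $X''$ on the sites, normalized by the degrees $d_i$, has its spectrum in $[0,6]$. By the matrix Hoeffding inequality \cite{Tropp}, a mean of $J$ independent centered symmetric matrices of order $m$ and norm at most $b$ has norm above $\sigma$ with probability at most $2m\exp(-J\sigma^2/(8b^2))$. Apply this to the Laplacians, and the scalar inequality to the $g_i^\psi$. For a suitable $J=\tO(1)$, the following event has probability at least $1-1/n$:
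\begin{itemize}
\item[(i)] the normalized Laplacians of $\tilde x$ and $x$ differ by at most $\sigma$ in norm, and
\item[(ii)] $|g_i^\psi|\le\sigma d_i$ for all $i$ and $\psi$.
\end{itemize}
Outside this event, \eqref{eq:n1} and \eqref{eq:n2} hold with $\zeta=\tO(n)$, because $x$ and $\hat x$ have total weight $n$ and $|z|,|h|\lesssim1$. So assume (i) and (ii). By (i), the bounds \eqref{eq:cheeger} hold for $w=\tilde x$.

Put $\zeta_0:=1+\|\hat x-\tilde x\|_1+\sigma^{-1}\sum_{\psi,i}(g_i^\psi)^2/d_i$. Define $\hat g_i^\psi$ like $g_i^\psi$, with $\hat x$ in place of $\tilde x$. Either $|g_i^\psi|\le2|\hat g_i^\psi|$ or $|g_i^\psi|\le2|g_i^\psi-\hat g_i^\psi|$, so (ii) gives
\[
 (g_i^\psi)^2/d_i\le4(\hat g_i^\psi)^2/d_i+2|g_i^\psi-\hat g_i^\psi|\,.
\]
By \eqref{eq:star}, the first term has mean $\lesssim n^{-1/2}$. The second terms sum to $\lesssim\|\hat x-\tilde x\|_1$. Hence the expectation of $\zeta_0$ on our event is $\tO(\sqrt n)$.

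We have $|g_i^\psi\theta_i|\le\sigma d_i\varrho(\theta_i)+(g_i^\psi)^2/(\sigma d_i)$, by (ii) if $|\theta_i|\ge1$ and by the arithmetic--geometric mean inequality otherwise. Therefore
\begin{equation}\label{eq:lin}
 \Big|\sum_ig_i^\psi\theta_i\Big|\le\sigma Q(\varphi)+\zeta_0\,.
\end{equation}
Bounding the remainders $D^\psi$ by \eqref{eq:rem} and \eqref{eq:cheeger}, we obtain, for all $\varphi\in\cK$,
\begin{equation}\label{eq:unif}
 \big|\ip{\hat x-x}{\psi(\varphi)-\psi(\varphi^\circ)}\big|\lesssim Q(\varphi)+\zeta_0\,.
\end{equation}

\paragraph{Comparing the minimizers.}
First-order optimality of $\varphi^\circ$ gives $\Psi(\varphi)-\Psi(\varphi^\circ)+\sum_ex_e(\ell_e^z+\gamma\ell_e^h)\tau_e\ge0$. So the excess $E(\varphi):=\Phi_x(\varphi)-\Phi_x(\varphi^\circ)$ is at least $\gamma\ip{x}{D^h}$. By \eqref{eq:rem} and \eqref{eq:cheeger},
\begin{equation}\label{eq:excess}
 \gamma\Big(Q(\varphi)+\ip{x}{(h(\varphi)-h(\varphi^\circ))^2}\Big)\lesssim E(\varphi)\,.
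\end{equation}
The same optimality condition and \eqref{eq:lin} give
\[
 \Phi_{\tilde x}(\varphi)-\Phi_{\tilde x}(\varphi^\circ)\ge\gamma\ip{\tilde x}{D^h}-2\gamma\big(\sigma Q(\varphi)+\zeta_0\big)\,.
\]
By \eqref{eq:rem} and \eqref{eq:cheeger}, we can fix $\sigma$ so small that $\ip{\tilde x}{D^h}\ge3\sigma Q(\varphi)$. At $\varphi=\hat\varphi$ the left side is $\lesssim\gamma\zeta_0$, since $\hat\varphi$ nearly minimizes $\Phi_{\hat x}$ and $\|\hat x-\tilde x\|_1\le\zeta_0$. Hence $Q(\hat\varphi)\lesssim\zeta_0$. By \eqref{eq:unif} and the near-minimality of $\hat\varphi$ again, $E(\hat\varphi)\lesssim\gamma\zeta_0$. This proves \eqref{eq:n1} whenever $\zeta$ is a sufficiently large polylogarithmic multiple of $\zeta_0$.

Finally, choose the polylogarithmic $\gamma$ so large that \eqref{eq:unif} and \eqref{eq:excess} imply
\[
 E(\varphi)+\ip{\hat x-x}{z(\varphi)-z(\varphi^\circ)}\ge2\ip{x}{(h(\varphi)-h(\varphi^\circ))^2}-\tO(\zeta_0)\,.
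\]
We have $(h(\varphi)-h(\hat\varphi))^2\le2(h(\varphi)-h(\varphi^\circ))^2+2(h(\hat\varphi)-h(\varphi^\circ))^2$. By \eqref{eq:excess}, the $x$-weighted sum of the last term is $\lesssim E(\hat\varphi)=\tO(\zeta_0)$. This proves \eqref{eq:n2}.\qed

\end{document}
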